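\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\IA}{\mathrm{IA}_n(\mathbb{Z}/3\mathbb{Z})}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cv}{\overline{cv}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Acylindrically hyperbolic quotients of subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every subgroup of $\Out(F_n)$, finitely generated or not, either is virtually abelian or has a finite index subgroup which maps onto an acylindrically hyperbolic group. In particular, every subgroup of $\Out(F_n)$ is virtually abelian or SQ-universal.
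\end{abstract}

\section{Introduction}

Let $n\geq 2$ and let $F_n$ be a free group of rank $n$. This paper is about quotients of subgroups of $\Out(F_n)$. Suppose that a group $G$ acts by isometries on a geodesic Gromov-hyperbolic space $X$. A loxodromic element $\psi\in G$ is \emph{WPD} if, for all $x\in X$ and $D\geq 0$, there is $m$ such that only finitely many elements of $G$ move both $x$ and $\psi^m x$ by at most $D$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and has such an action with a WPD element \cite[Theorem~1.2]{Osi}. Let $\IA$ be the finite index subgroup of $\Out(F_n)$ acting trivially on $H_1(F_n,\ZZ/3\ZZ)$. Our main result is the following.

\begin{theo}\label{main}
Let $n\geq 2$ and let $H$ be a subgroup of $\IA$. Either $H$ is abelian, or $H$ maps onto an acylindrically hyperbolic group.
\end{theo}

Passing to a quotient is necessary, since $\Out(F_n)$ contains $F_2\times F_2$ when $n\geq 3$. Theorem~\ref{main} has a well-known counterpart for surfaces. Bestvina and Fujiwara \cite{BFu} introduced the WPD condition in order to show that a subgroup of a mapping class group is virtually abelian or has infinite dimensional second bounded cohomology. Dahmani, Guirardel and Osin \cite{DGO} then proved that such a subgroup is virtually abelian or virtually maps onto an acylindrically hyperbolic group. Both proofs rest on cutting the surface along an invariant multicurve and letting the subgroup act on the curve graph of a piece.

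For $\Out(F_n)$, the Tits alternative is due to Bestvina, Feighn and Handel \cite{BFH00,BFH05}. A subgroup which contains a fully irreducible element is virtually cyclic or acylindrically hyperbolic \cite{BF}, and $\Aut(F_n)$ is acylindrically hyperbolic by a theorem of Genevois and Horbez \cite{GeH}. The closest result on general subgroups is due to Handel and Mosher \cite{HM3}: a \emph{finitely generated} subgroup of $\Out(F_n)$ is virtually abelian or has infinite dimensional second bounded cohomology. They work with a weakening of WPD, called WWPD \cite{BBF2}. Such a conclusion does not provide quotients, since it also holds for some simple groups \cite{CF}. To our knowledge, Theorem~\ref{main} and Corollary~\ref{sq} below were open even for finitely generated subgroups.

The natural substitutes for curve graphs of subsurfaces are the relative free factor graphs, and the difficulty is that WPD elements are not easy to find there. For instance, write $F_n=A\ast B$ with $A$ and $B$ nonabelian, and let $a\in A$ be nontrivial. The automorphism which is the identity on $A$ and conjugates $B$ by $a$ has infinite order in $\Out(F_n)$, and has bounded orbits in the free factor graph relative to $\{[A]\}$. It commutes with every automorphism which is the identity on $A$ and preserves $\langle a\rangle\ast B$. So none of the latter is WPD in the stabilizer of $[A]$, however complicated it may be on $\langle a\rangle\ast B$. A second difficulty is that, for a sporadic free factor system, there is no useful factor graph at all.

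We now describe the proof. Its guiding idea comes from work of Guerch \cite{Gue}, which builds on work of Clay and Uyanik \cite{CU}. Guerch shows that every subgroup $H$ of $\Out(F_n)$ contains \emph{one} element with the same polynomially growing conjugacy classes as the whole of $H$. He argues along $H$-invariant free factor systems, separating sporadic from nonsporadic extensions. An element which is not yet generic is improved by multiplying large powers of it and of a conjugate, and the product is controlled by North-South dynamics. We apply this principle to stabilizers instead of growth.

Let $\F$ be a maximal proper $H$-invariant free factor system. As in \cite{HM3}, we may assume by induction that the restrictions of $H$ to $\F$ are abelian. If $\F$ is nonsporadic, then $H$ contains an element $\phi$ which is fully irreducible relative to $\F$. Using North-South dynamics on relative Outer space, we find a conjugacy class $[\gamma]$ which has only finitely many images under the elements that almost fix a long segment of the axis of $\phi$ (Proposition~\ref{finite}). A ping-pong argument then gives one element whose axis detects the stabilizer $K$ of the entire orbit $H\cdot[\gamma]$, and this element is WPD in $H/K$ (Proposition~\ref{general}). If $\F$ is sporadic, then $H$ maps to the automorphism group of a free factor, and the image contains a nonabelian group $N$ of inner automorphisms. We find an invariant subgroup which is filled by $N$, and then one element of $N$ which fills it on its own (Lemma~\ref{filling}). The method of \cite{GeH} shows that this element is WPD.

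Here are two consequences. A group $G$ is \emph{SQ-universal} if every countable group embeds in a quotient of $G$.

\begin{coro}\label{sq}
Every subgroup of $\Out(F_n)$ or of $\Aut(F_n)$ is virtually abelian or SQ-universal. Hence, if a group $\Gamma$ is not SQ-universal, every homomorphism $\Gamma\to\Out(F_n)$ has virtually abelian image.
\end{coro}

\begin{coro}\label{hb}
For every nonabelian subgroup $H$ of $\IA$, the space $H^2_b(H,\mathbb{R})$ is infinite dimensional.
\end{coro}

Corollary~\ref{hb} removes the finite generation hypothesis from the theorem of Handel and Mosher for subgroups of $\IA$. For other subgroups it only gives information on a finite index subgroup.

\section{Preliminaries}

\subsection{Free factor systems and subgroups of $\Out(F_n)$}

A \emph{free factor system} is a set $\F=\{[A_1],\ldots,[A_k]\}$ of conjugacy classes of nontrivial subgroups such that $F_n=A_1\ast\cdots\ast A_k\ast B$ for some subgroup $B$. It is \emph{proper} if $\F\neq\{[F_n]\}$. Free factor systems are ordered by inclusion up to conjugacy. Chains have bounded length, and every family of conjugacy classes is carried by a smallest free factor system. A proper system $\F$ is \emph{sporadic} if $\F=\{[A],[B]\}$ with $F_n=A\ast B$, or $\F=\{[A]\}$ with $F_n=A\ast\ZZ$. Otherwise it is \emph{nonsporadic}.

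We write $\Out(F_n,\F)$ for the stabilizer of $\F$. One of its elements is \emph{fully irreducible relative to $\F$} if none of its nontrivial powers preserves a proper free factor system strictly larger than $\F$. An element of $\IA\cap\Out(F_n,\F)$ fixes each $[A_i]$. It thus has a restriction in $\Out(A_i)$, which acts trivially on $H_1(A_i,\ZZ/3\ZZ)$.

\begin{theo}\label{IA}
Let $H$ be a subgroup of $\IA$.
\begin{enumerate}
\item[(1)] \cite[Theorems~II.3.1, II.4.1]{HM1} If the conjugacy class of an element or of a free factor is periodic under $h\in H$, then it is fixed by $h$.
\item[(2)] \cite{BFH00,BFH05,BFH04,HM2} If $H$ is not abelian, it contains a nonabelian free group.
\item[(3)] \cite{HM1,GH} If $\F$ is maximal among proper $H$-invariant free factor systems and is nonsporadic, then $H$ contains an element which is fully irreducible relative to $\F$.
\end{enumerate}
\end{theo}

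Assertion~(3) is proved in \cite{HM1} for finitely generated subgroups, and in \cite{GH} in general. We also need two results of Guirardel and Levitt.

\begin{theo}\label{mccool}
\begin{enumerate}
\item[(1)] \cite[Theorem~1.5]{GL2} The pointwise stabilizers in $\Out(F_n)$ of sets of conjugacy classes of elements satisfy the descending chain condition.
\item[(2)] \cite[Section~4]{GL1} Let $\mathcal{H}$ be a finite family of finitely generated subgroups, such that $F_n$ has no free splitting relative to $\mathcal{H}$. The group of outer automorphisms which act by a conjugation on each member of $\mathcal{H}$ has a finite index subgroup mapping, with abelian kernel, to a finite product of mapping class groups of compact surfaces. The map is given by restriction to the surface vertex groups of a JSJ decomposition.
\end{enumerate}
\end{theo}

\subsection{Trees and bounded cancellation}\label{trees}

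Let $F$ be a nonabelian free group of finite rank. Let $\cv(F)$ be the space of nontrivial minimal very small actions of $F$ on $\mathbb{R}$-trees, with the topology given by the translation length functions $\ell_T$. Its projectivization is compact. In a tree of $\cv(F)$, arc stabilizers are cyclic or trivial, and point stabilizers have rank at most that of $F$ \cite{GaL}. The group $\Out(F)$ acts on the right by $\ell_{Th}(\alpha)=\ell_T(h\alpha)$, and on the left by $hT=Th^{-1}$.

Fix a basis of $F$, and let $\|T\|$ be the sum of the translation lengths in $T$ of all products of one or two basis elements. This function is continuous, homogeneous and positive on $\cv(F)$.

Let $u\colon S\to T$ be an equivariant map between trees. We say that $B$ is a \emph{cancellation constant} for $u$ if $u([x,y])$ always lies in the $B$-neighborhood of $[u(x),u(y)]$. For a segment $\sigma=[x,y]$, put $|u\sigma|=d(u(x),u(y))$. When a segment is cut in two at a point, the sum of the two resulting lengths exceeds $|u\sigma|$ by at most $2B$. This has two consequences.
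\begin{enumerate}
\item[(B1)] If $\sigma\subseteq\sigma'$, then $|u\sigma'|\geq|u\sigma|-4B$.
\item[(B2)] If a fundamental domain of the axis of $\alpha$ in $S$ contains $N$ segments $\sigma_i$ with disjoint interiors and with $|u\sigma_i|\geq L$, then $\ell_T(\alpha)\geq N(L-4B)$.
\end{enumerate}

\begin{lem}\label{lip}
Let $S\in\cv(F)$ be simplicial with trivial edge stabilizers. There is $C_S$ such that, for every $h\in\Out(F)$ preserving the set of conjugacy classes of vertex stabilizers of $S$, there is an equivariant map $S\to Sh$ for which $C_S\|Sh\|$ is both a Lipschitz constant and a cancellation constant.
\end{lem}

\begin{proof}
Let $T=Sh$. The characteristic sets in $T$ of two basis elements are at distance at most $\|T\|$. By Helly's property, some point $y\in T$ is moved by at most $3\|T\|$ by every basis element. Choose representatives of the orbits of vertices of $S$. Send those with trivial stabilizer to $y$, and each of the others to the point of $T$ fixed by its stabilizer. These stabilizers are finitely generated, so the distance from such a point to $y$ is at most a fixed multiple of $\|T\|$. Extending equivariantly, and linearly on edges, gives the Lipschitz bound. The cancellation bound follows from \cite[Lemma~3.1]{BFH97}, applied after precomposing with a collapse map from a fixed free simplicial tree to $S$.
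\end{proof}

\subsection{Relatively fully irreducible outer automorphisms}\label{irr}

Let $\F$ be a nonempty nonsporadic free factor system of $F_n$. Let $\OO\subseteq\cv(F_n)$ be the set of simplicial trees with trivial edge stabilizers whose nontrivial vertex stabilizers are given by $\F$, and let $\overline{\OO}$ be its closure. Let $X$ be the free factor graph relative to $\F$, and let $\pi\colon\OO\to X$ be the natural $\Out(F_n,\F)$-equivariant map (see \cite{GH}). In this section and in Section~\ref{nonsporadic}, full irreducibility is relative to $\F$.

\begin{theo}\label{factor}
\begin{enumerate}
\item[(1)] \cite{Gup,GH} The graph $X$ is hyperbolic. Fully irreducible elements are loxodromic, and all other elements have bounded orbits.
\item[(2)] \cite{GH} There is a continuous equivariant map $\partial\pi$ from the set of projective classes of \emph{arational} trees of $\overline{\OO}$ to $\partial X$. If a sequence $(S_i)$ in $\OO$ converges projectively to an arational tree $T$, then $\pi(S_i)$ converges to $\partial\pi(T)$.
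\item[(3)] \cite{Gup,GH} A fully irreducible element $\phi$ fixes exactly two points $[T_+]$ and $[T_-]$ of $\mathbb{P}\overline{\OO}$. Both are arational, and $T_\pm\phi^{\pm1}=\lambda_\pm T_\pm$ with $\lambda_\pm>1$. For every $[T]\neq[T_\mp]$, the sequence $[T\phi^{\pm t}]$ converges to $[T_\pm]$.
\item[(4)] \cite[Proposition~3.1(1)]{Gue} A fully irreducible element of $\IA$ fixes, up to inversion, at most one conjugacy class of root-free elements not carried by $\F$.
\end{enumerate}
\end{theo}

Let $\phi$ be fully irreducible and let $\lambda=\lambda_+$. By \cite{BH,FM}, there are $S\in\OO$ and a \emph{train track map} $f\colon S\to S$ representing $\phi$. This map sends vertices to vertices, stretches every edge by $\lambda$, and has a primitive transition matrix. All its powers are injective on edges. We scale $S$ so that its edges have length at least $1$, and write $\ell=\ell_S$. We may take $T_+=\lim\lambda^{-t}S\phi^t$.

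A \emph{$k$-tile} is the image of an edge under $f^k$. A path is \emph{legal} if all powers of $f$ are injective on it. A \emph{turn} is a pair of distinct edges with a common vertex. Let $i(\alpha)$ be the number of illegal turns in one period of the axis of $\alpha$. We use three standard facts.
\begin{enumerate}
\item[(T1)] For all $k$ and $N$, if $t$ is large enough, then every $t$-tile contains $N$ disjoint translates of every $k$-tile.
\item[(T2)] We have $i(\phi\alpha)\leq i(\alpha)\leq\ell(\alpha)$. There is $L_0$ such that, if $\ell(\alpha)>L_0\,i(\alpha)$, then for every $k\geq0$ some fundamental domain of the axis of $\phi^k\alpha$ contains a $k$-tile.
\item[(T3)] There are $\gamma\in F_n$ and $k_0$ such that every turn of the axis of $\gamma$ lies in a $k_0$-tile.
\end{enumerate}
For (T2), one takes $L_0$ to be $2B/(\lambda-1)$ plus twice the maximal edge length, where $B$ is a cancellation constant for $f$. For (T3), take a tile which crosses an oriented edge $e$ and a translate $\gamma e$ in the same direction.

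For $t\geq0$, let $\gamma_t$ represent $\phi^t[\gamma]$. Its axis is a concatenation of $t$-tiles, and $\ell(\gamma_t)=\lambda^t\ell(\gamma)$. Every segment of this axis of length at most $\lambda^t$ lies in two consecutive $t$-tiles, hence in a $(t+k_0)$-tile.

\subsection{Actions on hyperbolic graphs}

Let a group $H$ act on a $\delta$-hyperbolic graph $X$, which need not be locally finite. We recall three elementary facts.
\begin{enumerate}
\item[(H1)] There is $D_0=D_0(\delta)$ with the following property. Let $[x,y]$ be a geodesic and let $D\geq0$. Let $V$ be the set of elements of $H$ which move by at most $D_0$ every point of $[x,y]$ at distance at least $D+D_0$ from $x$ and $y$. Then the set of elements moving both $x$ and $y$ by at most $D$ is covered by finitely many left translates of $V$.
\item[(H2)] Let $(x_t)$ be a quasigeodesic ray converging to $\xi\in\partial X$. There is $D_1$ such that every subgroup with bounded orbits which fixes $\xi$ moves $x_t$ by at most $D_1$ for all large $t$.
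\item[(H3)] If $K$ is a normal subgroup with bounded orbits, then $H/K$ acts on a hyperbolic graph whose orbits are $H$-equivariantly quasi-isometric to those of $H$ in $X$.
\end{enumerate}
For (H1), such an element shifts the middle of $[x,y]$ along itself by at most $D$, up to an error depending only on $\delta$. One sorts the elements according to this shift. For (H2), use a ray to $\xi$ issued from a quasi-center of an orbit. For (H3), the set of points whose $K$-orbit has diameter at most a large constant is $H$-invariant and quasiconvex. One takes the quotient by $K$ of a large neighborhood of this set.

\section{Nonsporadic extensions and generic loxodromic elements}\label{nonsporadic}

We keep the notation of Section~\ref{irr}. Let $x_t=\phi^t\pi(S)$ for $t\in\ZZ$. For $h\in\Out(F_n,\F)$, put $\|h\|=\|Sh\|$ and $h_t=\phi^{-t}h\phi^t$. For $D,M\geq0$, let
\[
Z(D)=\{h\mid d(x_0,hx_0)\leq D\},\qquad
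\Sigma(D,M)=\{h\mid h_t\in Z(D)\text{ for all }|t|\leq M\}.
\]
Thus $\Sigma(D,M)$ is the set of elements which move $x_{-M},\ldots,x_M$ by at most $D$. Both sets are invariant under inversion.

We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ which may depend on $\phi$, $f$, $\gamma$ and $D$, but not on $h$, $t$ or $M$. By Lemma~\ref{lip}, we have
\begin{equation}\label{sub}
\ell(h\alpha)\lesssim\|h\|\,\ell(\alpha),\qquad\|gh\|\lesssim\|g\|\,\|h\|.
\end{equation}
Moreover, $\|\phi^t\|\lesssim\lambda^t$ for $t\geq0$.

The next two lemmas show that almost fixing a long segment of the axis of $\phi$ in $X$ forces almost fixing $S$. In the absolute case, this kind of statement goes back to Algom-Kfir \cite{AK}.

\begin{lem}\label{stretch}
Let $D\geq0$. There is $q$ such that the following hold for every $h\in Z(D)$.
\begin{enumerate}
\item[(1)] If a fundamental domain of the axis of $\alpha$ contains $N$ $q$-tiles with disjoint interiors, then $\ell(h\alpha)\geq N\|h\|$.
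\item[(2)] For $t\geq q$, we have $\ell(h\gamma_t)\gtrsim\lambda^t\|h\|$.
\item[(3)] For $t\in\ZZ$, we have $\|h\phi^t\|\gtrsim\|h\|\,\|\phi^t\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\mathcal{K}$ be the closure of $\{Sh/\|h\|\mid h\in Z(D)\}$ in $\overline{\OO}$. It is compact. The points $\pi(Sh)$ with $h\in Z(D)$ form a bounded set. Hence $\mathcal{K}$ contains no multiple of $T_-$, by Theorem~\ref{factor}(2) and~(3).

Let $R\in\mathcal{K}$. Since $[R\phi^t]\to[T_+]$, we have
\[
\frac{\|R\phi^{t+1}\|}{\|R\phi^t\|}\longrightarrow\lambda>1,\qquad
\frac{\ell_R(\gamma_t)}{\|R\phi^t\|}\longrightarrow\frac{\ell_{T_+}(\gamma)}{\|T_+\|}>0.
\]
Thus $\ell_R(\gamma_t)\to\infty$. Let $m$ be the number of edges in a period of the axis of $\gamma$, and let $A=m(8C_S+1)$. By compactness there is $t_0$ such that every $R\in\mathcal{K}$ satisfies $\ell_R(\gamma_t)>A$ for some $0\leq t\leq t_0$. By (T1), there is $q$ such that every $q$-tile contains a translate of every $t$-tile with $t\leq t_0$.

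Let $h\in Z(D)$, and let $u\colon S\to Sh$ be given by Lemma~\ref{lip}. Choose $t\leq t_0$ with $\ell(h\gamma_t)>A\|h\|$. A period of the axis of $\gamma_t$ consists of $m$ $t$-tiles, so one of them, say $\sigma$, satisfies $|u\sigma|\geq(8C_S+1)\|h\|$. By (B1), every $q$-tile $\sigma'$ satisfies $|u\sigma'|\geq(4C_S+1)\|h\|$. Now (B2) gives~(1).

(2) A period of the axis of $\gamma_t$ is a concatenation of $q$-tiles, and their number is $\gtrsim\lambda^t$. Apply~(1).

(3) For $t\geq q$, we have $\|h\phi^t\|\gtrsim\ell(h\gamma_t)\gtrsim\lambda^t\|h\|\gtrsim\|\phi^t\|\,\|h\|$. For $0\leq t<q$, the inequality follows from \eqref{sub}. For $t<0$, apply the same argument to a train track map for $\phi^{-1}$. Replacing $S$ by another tree of $\OO$ changes norms by a bounded factor and changes $D$ by a bounded amount.
\end{proof}

\begin{lem}\label{bounded}
Let $D\geq0$. There is $M_0$ such that, for all $M\geq M_0$, $h\in\Sigma(D,M)$ and $|t|\leq M$, we have $\|h_t\|\lesssim1$ and $\|h_t^{-1}\|\lesssim1$.
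\end{lem}

\begin{proof}
Let $h\in\Sigma(D,M)$ and $|s|,|t|\leq M$. Since $h_s\phi^{t-s}=\phi^{t-s}h_t$, Lemma~\ref{stretch}(3) and \eqref{sub} give $\|h_s\|\,\|\phi^{t-s}\|\lesssim\|\phi^{t-s}\|\,\|h_t\|$. The same argument applies to $h^{-1}$. Hence
\begin{equation}\label{compare}
\|h_s\|\lesssim\|h_t\|,\qquad\|h_s^{-1}\|\lesssim\|h_t^{-1}\|.
\end{equation}

Let $\alpha$ represent $h^{-1}[\gamma]$, so that $\phi^t[\alpha]=h_{-t}^{-1}[\gamma_t]$. For $q\leq t\leq M$, Lemma~\ref{stretch}(2), \eqref{compare} and \eqref{sub} give
\[
\ell(\phi^t\alpha)\gtrsim\lambda^t\|h_{-t}^{-1}\|\gtrsim\lambda^t\|h^{-1}\|\gtrsim\lambda^t\ell(\alpha).
\]
So there is $t_1\geq q$, independent of $h$ and $M$, such that whenever $M\geq t_1$ we have
\[
\ell(\phi^{t_1}\alpha)>L_0\,\ell(\alpha)\geq L_0\,i(\phi^{t_1}\alpha).
\]
Put $M_0=t_1+q$ and assume that $M\geq M_0$. By (T2), a fundamental domain of the axis of $\phi^{M_0}\alpha$ contains a $q$-tile. Lemma~\ref{stretch}(1), applied to $h_{-M_0}$, yields
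\[
\|h_{-M_0}\|\leq\ell(h_{-M_0}\phi^{M_0}\alpha)=\ell(\gamma_{M_0})\lesssim1.
\]
By \eqref{compare}, this bounds $\|h_t\|$ for all $|t|\leq M$. Replacing $h$ by $h^{-1}$ gives the other bound.
\end{proof}

Since $S$ is not locally finite, infinitely many conjugacy classes may have the same length. The next proposition deals with this. It plays the role of the WWPD statements of \cite{HM3}.

\begin{prop}\label{finite}
For every $D\geq0$, there is $M$ such that $\Sigma(D,M)\cdot[\gamma]$ is finite.
\end{prop}

\begin{proof}
Let $M\geq M_0$, let $h\in\Sigma(D,M)$ and let $\Psi\in\Aut(F_n)$ represent $h$. By Lemmas~\ref{lip} and~\ref{bounded}, there are a $\Psi$-equivariant map $u\colon S\to S$ and a $\Psi^{-1}$-equivariant map $u'\colon S\to S$ with Lipschitz constants $\lesssim1$. Their compositions fix every vertex with nontrivial stabilizer. These vertices are coarsely dense because $\F\neq\varnothing$. Hence $u$ is a quasi-isometry whose constants do not depend on $h$ or $M$.

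For a line $l$ of $S$, let $\Psi(l)$ be the line which fellow travels $u(l)$. By stability of quasigeodesics, there is $r$, independent of $h$ and $M$, with the following property.
\begin{enumerate}
\item[($\ast$)] Suppose that $\Psi(l)$ takes a turn $\tau$ at a vertex $y$. Then there is a segment $\sigma\subseteq l$ of length $r$, whose midpoint is mapped by $u$ within distance $r$ of $y$, such that $\Psi(l')$ takes the turn $\tau$ for every line $l'$ containing $\sigma$.
\end{enumerate}
Fix $s$ with $\lambda^s\geq r$. Let $\mathcal{T}_p$ be the finite set of orbits of turns taken by $p$-tiles.

\step{Claim.} There is $p$, independent of $h$ and $M$, such that if $M\geq p$, then the orbit of every turn of the axis of $\Psi(\gamma_s)$ belongs to $\mathcal{T}_p$.

\medskip
Let $\tau$ be such a turn, and let $\sigma$ be the segment of the axis of $\gamma_s$ given by ($\ast$). It lies in an $(s+k_0)$-tile. Choose $r'$, independent of $h$ and $M$, such that points at distance at least $r'$ have $u$-images at distance more than $2r$. By (T1), a fundamental domain of the axis of $\gamma_p$ contains $N(p)$ translates of $\sigma$ whose midpoints are $r'$-far from each other and from the ends of the domain. Here $N(p)$ does not depend on $h$ or $\sigma$, and it tends to infinity with $p$. By ($\ast$) and equivariance, the axis of $\Psi(\gamma_p)$ takes a translate of $\tau$ at $N(p)$ distinct vertices of one period.

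On the other hand, $h[\gamma_p]=\phi^p(h_p[\gamma])$. By Lemma~\ref{bounded}, a period of the axis of $h_p\gamma$ has at most $N_0$ edges, where $N_0$ does not depend on $h$, $M$ or $p\leq M$. Apply $f^p$ and tighten. We see that a period of the axis of $\Psi(\gamma_p)$ is a concatenation of at most $N_0$ subsegments of $p$-tiles. So at most $N_0$ of its turns have their orbit outside $\mathcal{T}_p$. The claim follows by choosing $p$ with $N(p)>N_0$.

\medskip
Fix $M\geq\max(M_0,p)$. For $h\in\Sigma(D,M)$, the class $h[\gamma_s]$ has bounded length and all its turns are in $\mathcal{T}_p$. Edge stabilizers are trivial, so a conjugacy class is determined by the sequence of orbits of ordered turns along one period of its axis. Hence $\Sigma(D,M)\cdot[\gamma_s]$ is finite. Finally, if $h\in\Sigma(D,M+s)$, then $h_{-s}\in\Sigma(D,M)$ and $h[\gamma]=\phi^{-s}h_{-s}[\gamma_s]$. Thus $\Sigma(D,M+s)\cdot[\gamma]$ is finite.
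\end{proof}

We now construct the generic element. As in \cite[Section~4]{Gue}, it is obtained by multiplying large powers of two conjugate elements.

\begin{prop}\label{general}
Let $H$ be a subgroup of $\IA\cap\Out(F_n,\F)$ which contains $\phi$ and has no finite orbit in $\partial X$. Let $K$ be the normal subgroup of $H$ consisting of the elements which fix every conjugacy class in $H\cdot[\gamma]$. Then $H/K$ is acylindrically hyperbolic.
\end{prop}

\begin{proof}
Let $\xi_\pm=\lim_{t\to\pm\infty}x_t$. Since $(x_t)$ is a quasigeodesic, there is $\kappa$ with the following property. For every $M$, the points $\xi_\pm$ have open neighborhoods $U_\pm$ in $X\cup\partial X$ such that every geodesic segment from $U_-$ to $U_+$ passes within distance $\kappa$ of each of $x_{-M},\ldots,x_M$. Let $D=D_0+2\kappa$, with $D_0$ as in (H1). Fix $M$ as in Proposition~\ref{finite}, and then fix $U_\pm$.

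For $g\in H$, let $G_g$ be the stabilizer of $g[\gamma]$ in $H$. For $\zeta=(\zeta_-,\zeta_+)\in(\partial X)^2$, put
\[
K(\zeta)=\bigcap\,\{G_g\mid \zeta_-\in gU_-\text{ and }\zeta_+\in gU_+\},
\]
where an empty intersection is $H$. Then $K\subseteq K(\zeta)$ and $K(g\zeta)=gK(\zeta)g^{-1}$. By Theorem~\ref{mccool}(1), the group $K(\zeta)$ is already the intersection of finitely many of these $G_g$. Hence $K(\zeta')\subseteq K(\zeta)$ for every $\zeta'$ in some neighborhood of $\zeta$.

Consider the pairs $\eta=(\eta_-,\eta_+)$ of repelling and attracting points of loxodromic elements of $H$ such that $K(\eta)\subseteq G_1$. The pair $(\xi_-,\xi_+)$ is one of them. By Theorem~\ref{mccool}(1), we may choose such a pair $\eta$ with $K(\eta)$ minimal. Let $\psi\in H$ be a corresponding loxodromic element.

\step{Claim 1.} We have $K(\eta)=K$.

\medskip
Call $g\in H$ \emph{transverse} if $\{g\eta_-,g\eta_+\}$ is disjoint from $\{\eta_-,\eta_+\}$. Let $g$ be transverse, and let $\theta=g\psi g^{-1}$. Let $V_-\times V_+$ be an open neighborhood of $\eta$ on which $K(\cdot)\subseteq K(\eta)$. Since $\psi$ fixes $\eta$, it normalizes $K(\eta)$. So the same inclusion holds on $\psi^kV_-\times\psi^kV_+$ for every $k$. For large $k$, this open set contains $(g\eta_-,\eta_+)$.

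In the same way, $K(\cdot)\subseteq gK(\eta)g^{-1}$ on $\theta^{-k}gV_-\times\theta^{-k}gV_+$. For large $k$, this open set also contains $(g\eta_-,\eta_+)$.

For large $m$, the element $\psi^m\theta^m$ is loxodromic, and its pair of fixed points $\eta'$ is arbitrarily close to $(g\eta_-,\eta_+)$. Therefore $K(\eta')\subseteq K(\eta)\cap gK(\eta)g^{-1}$. By minimality, $K(\eta)\subseteq gK(\eta)g^{-1}$.

Every $g\in H$ is a product of two transverse elements. Indeed, as $H$ has no finite orbit in $\partial X$, it contains a loxodromic element $\chi$ whose fixed points avoid $\eta_\pm$ and $g^{-1}\eta_\pm$. Then $g\chi^{-k}$ and $\chi^k$ are transverse for large $k$. Hence $K(\eta)\subseteq gK(\eta)g^{-1}$ for every $g\in H$. Since $K(\eta)\subseteq G_1$, we get $K(\eta)\subseteq G_g$ for every $g\in H$. This proves Claim~1.

\step{Claim 2.} For every $D'\geq0$ and all large $m$, the set $W$ of elements of $H$ which move both $\psi^{-m}x_0$ and $\psi^mx_0$ by at most $D'$ is contained in finitely many cosets of $K$.

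\medskip
By Claim~1, there are $g_1,\ldots,g_k\in H$ with $\eta_\pm\in g_jU_\pm$ for all $j$ and $K=\bigcap_jG_{g_j}$. For large $m$, we have $\psi^{\pm m}x_0\in g_jU_\pm$ for all $j$. So a geodesic $[\psi^{-m}x_0,\psi^mx_0]$ passes within distance $\kappa$ of all the points $g_jx_t$ with $|t|\leq M$. For large $m$, it does so at distance at least $D'+D_0$ from its endpoints. By (H1), the set $W$ is covered by finitely many left translates of
\[
V=H\cap\bigcap_{j=1}^k g_j\Sigma(D,M)g_j^{-1}.
\]
By Proposition~\ref{finite}, the tuple $(g_1[\gamma],\ldots,g_k[\gamma])$ has finitely many images under $V$. Its stabilizer in $H$ is $K$. This proves Claim~2.

\medskip
The group $K$ fixes all the classes $[\gamma_t]$. Their roots have pairwise distinct positive lengths in $S$. By Theorem~\ref{factor}(1) and~(4), the group $K$ therefore contains no loxodromic element. If $K$ had unbounded orbits, it would have a unique limit point in $\partial X$, and this point would be fixed by $H$. So $K$ has bounded orbits.

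Consider the action of $H/K$ given by (H3). By Claim~2, the image of $\psi$ is a loxodromic WPD element. The group $H/K$ is not virtually cyclic, because $H$ contains independent loxodromic elements.
\end{proof}

\begin{prop}\label{elementary}
Let $H$ be a subgroup of $\IA\cap\Out(F_n,\F)$ which contains $\phi$ and has a finite orbit in $\partial X$. Suppose that the image of $H$ in $\Out(A)$ is abelian for every $[A]\in\F$. Then $H$ is abelian.
\end{prop}

\begin{proof}
The finite orbit consists of fixed points of $\phi$. After possibly replacing $\phi$ by $\phi^{-1}$, a subgroup $H_0$ of index at most $2$ fixes $\xi=\lim_{t\to+\infty}x_t$. As $x_t=\pi(S\phi^{-t})$, we have $\xi=\partial\pi(T_-)$ and $\xi\neq\partial\pi(T_+)$.

Suppose that $[T]\neq[T_-]$ is arational with $\partial\pi(T)=\xi$. Then $[T\phi^t]\to[T_+]$, and continuity gives $\partial\pi(T_+)=\xi$, which is false. Hence $H_0$ fixes $[T_-]$, and its commutator subgroup $H'$ fixes $T_-$ itself. By Theorem~\ref{factor}(3), no element of $H'$ is fully irreducible. So every element of $H'$ has bounded orbits in $X$.

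\step{Claim.} Every $h\in H'$ fixes $[\gamma_t]$ for all large $t$, and is polynomially growing.

\medskip
Let $D_1$ be given by (H2), and let $M\geq M_0$ be given by Proposition~\ref{finite} for $D=D_1$. For all large $t$, the group $\phi^{-t}\langle h\rangle\phi^t$ is contained in $\Sigma(D_1,M)$. Thus $[\gamma_t]$ is $h$-periodic, hence fixed by Theorem~\ref{IA}(1).

By Lemma~\ref{bounded}, the norms $\|\phi^{-t}h^j\phi^t\|$ are bounded independently of $j$. So the sequence $(\ell(h^j\alpha))_j$ is bounded for every $\alpha$. Represent $h$ by a relative train track map in which an invariant subgraph realizes $\F$ \cite{BH}. This subgraph contains no exponentially growing stratum, since the restrictions of $h$ to $\F$ are trivial. An exponentially growing stratum outside it would give some $\alpha$ for which $\ell(h^j\alpha)$ is unbounded. This proves the claim.

\medskip
Suppose that $H$ is not abelian. By Theorem~\ref{IA}(2), the group $H'$ contains a free group $H_1$ of rank $2$. By the claim, there is $s$ such that $H_1$ fixes $[\gamma_t]$ for all $t\geq s$.

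Let $\mathcal{G}$ be the smallest free factor system carrying $\F$ and these classes. Then $\phi\mathcal{G}\leq\mathcal{G}$, so $\phi\mathcal{G}=\mathcal{G}$ because chains have bounded length. Since $\mathcal{G}$ is strictly larger than $\F$, we get $\mathcal{G}=\{[F_n]\}$. Finitely many of the classes $[\gamma_t]$ suffice for this. Hence Theorem~\ref{mccool}(2) applies to the family formed by $\F$ and the corresponding cyclic groups.

A finite index subgroup of $H_1$ therefore maps, with abelian kernel, to a product of mapping class groups. By the claim, no element in the image has a pseudo-Anosov component. So the image is virtually abelian \cite{Iva}; for a nonorientable surface, lift to the orientation cover. Thus $H_1$ is virtually solvable, a contradiction.
\end{proof}

\section{Sporadic extensions and inner automorphisms}

For $g$ in a free group, let $\ad_g$ be the conjugation by $g$. The goal of this section is Proposition~\ref{inner}, which produces a quotient from two noncommuting inner automorphisms.

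Let $L$ be a nonabelian free group of finite rank, with Cayley tree $T_0$ and length function $\ell=\ell_{T_0}$. For $\theta\in\Aut(L)$, write $\|\theta\|=\|T_0\theta\|$. We say that $g\in L$ is \emph{dominant} if
\[
\|\theta\|\leq\ell(\theta g)\qquad\text{for every }\theta\in\Aut(L).
\]

\begin{lem}\label{filling}
Let $F$ be a free group of finite rank, let $H$ be a subgroup of $\Aut(F)$, and let $N$ be a nonabelian $H$-invariant subgroup of $F$. There is a finitely generated $H$-invariant subgroup $L$ containing $N$ such that some element of $N$ is dominant in $L$.
\end{lem}

\begin{proof}
We use a classical fact of Takahasi (see \cite[Section~2.4]{MKS}). The intersection of a decreasing sequence of subgroups of $F$ of rank at most $k$ has rank at most $k$, and is a free factor of all but finitely many terms.

Let $k$ be the least rank of an $H$-invariant subgroup containing $N$. By this fact, every decreasing sequence of such subgroups of rank $k$ is eventually constant. Let $L$ be a minimal one.

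\step{Claim.} For every $T\in\cv(L)$, some element of $N$ has positive translation length in $T$.

\medskip
Suppose that the set $\mathcal{Z}$ of trees of $\cv(L)$ in which every element of $N$ is elliptic is nonempty. Let $T\in\mathcal{Z}$. Any finite subset of $N$ has a common fixed point in $T$, and two noncommuting elements fix no arc. Hence $N$ fixes a unique point of $T$. Its stabilizer $L_T$ is a proper subgroup of $L$. The group $H$ permutes $\mathcal{Z}$, so $L'=\bigcap_{T\in\mathcal{Z}}L_T$ is $H$-invariant. It contains $N$.

Let $J$ be a finitely generated subgroup with $N\subseteq J\subseteq L$. Either $J\subseteq L_T$, or the minimal subtree of $J$ in $T$ belongs to $\cv(J)$. In the second case $N$ fixes a point of this subtree, and $J\cap L_T$ is the stabilizer of that point. In both cases, the rank of $J\cap L_T$ is at most that of $J$. By induction, finite intersections of the groups $L_T$ have rank at most $k$.

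Since $L$ is countable, $L'$ is the intersection of a decreasing sequence of such finite intersections. So it has rank at most $k$. This contradicts the choice of $L$ and proves the claim.

\medskip
By compactness, there are $a_1,\ldots,a_r\in N$ and $c>0$ such that $\max_j\ell_T(a_j)\geq c\|T\|$ for every $T\in\cv(L)$. Commuting nontrivial elements have proportional translation lengths, so we may assume that the $a_j$ pairwise do not commute.

Let $g=a_1^m\cdots a_r^m$. The cancellation between cyclically consecutive factors is bounded independently of $m$. Hence there is $m_0$ such that, for all large $m$ and every $j$, a fundamental domain of the axis of $g$ in $T_0$ contains $m-m_0$ periods of the axis of a conjugate of $a_j$. By Lemma~\ref{lip} and (B2), every $\theta\in\Aut(L)$ satisfies
\[
\ell(\theta g)\geq\big((m-m_0)c-4C_{T_0}\big)\|\theta\|.
\]
So $g$ is dominant when $m$ is large.
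\end{proof}

The next lemma follows the method of Genevois and Horbez \cite{GeH}, in particular their use of the persistence of long intersections of axes. We give the proof because we need it for the specific element found above.

\begin{lem}\label{wpd}
If $g\in L$ is dominant, then $\Aut(L)$ acts on a hyperbolic space with $\ad_g$ as a loxodromic WPD element.
\end{lem}

\begin{proof}
The group $\Aut(L)$ acts on $\partial T_0$, hence on the set of lines of $T_0$. Let $Y_0$ be the axis of $g$, let $\mathcal{Y}$ be its orbit, and let $E$ be its stabilizer. The line $\theta Y_0$ is the axis of $\theta g$, so distinct lines of $\mathcal{Y}$ have no common endpoint.

Elements of $E$ send $g$ to $g^{\pm1}$, so they have bounded norm. By the proof of Lemma~\ref{lip}, only finitely many outer classes have norm below a given bound. The inner automorphisms in $E$ form a cyclic group. Hence $\langle\ad_g\rangle$ has finite index in $E$.

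\step{Claim 1.} There is an integer $P\geq 0$ with the following property. Let $\theta\in\Aut(L)$, let $k\geq1$ be an integer, and let $\sigma\subseteq Y_0$ be a segment of length $(k+P)\ell(g)$. Then there is a segment $\sigma'\subseteq\theta Y_0$ of length at least $k\,\ell(\theta g)$ which is contained in $\theta l$ for every line $l$ containing $\sigma$.

\medskip
By Lemma~\ref{lip} and dominance, there is a $\theta$-equivariant map $u\colon T_0\to T_0$ with cancellation constant $B=C_{T_0}\ell(\theta g)$. Write $\sigma=[x,g^{k+P}x]$. The points $u(x)$ and $u(g^{k+P}x)$ are at distance at least $(k+P)\ell(\theta g)$. They are $B$-close to $\theta l$ for every line $l\supseteq\sigma$, including $l=Y_0$. Remove a length $B$ at each end of the segment joining them. This gives $\sigma'$, provided that $P\geq2C_{T_0}$, and proves Claim~1.

\medskip
For $Y,Z\in\mathcal{Y}-\{Y_0\}$, let $\pr(Y)$ be the nearest point projection of $Y$ to $Y_0$. Let $d_0(Y,Z)$ be the diameter of $\pr(Y)\cup\pr(Z)$. Put $\vartheta=(\ell(g)+2+P)\ell(g)$.

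\step{Claim 2.} Let $Y$ and $Z$ be distinct lines of $\mathcal{Y}$.
\begin{enumerate}
\item[(a)] If $Y\neq Y_0$, then $\pr(Y)$ has diameter at most $\vartheta$.
\item[(b)] If $Y,Z\neq Y_0$, $Y=\theta Y_0$ and $d_0(Y,Z)>3\vartheta$, then $d_0(\theta^{-1}Y_0,\theta^{-1}Z)\leq\vartheta$.
\item[(c)] There are only finitely many lines $\theta Y_0\notin\{Y,Z\}$ with $d_0(\theta^{-1}Y,\theta^{-1}Z)>3\vartheta$.
\end{enumerate}

For (a), suppose that $Y=\theta Y_0$ shares a segment of length $\vartheta$ with $Y_0$. Apply Claim~1 to $\theta^{-1}$, with $l=Y$ and $k=\ell(g)+2$. The axes of $g$ and $\theta^{-1}g$ then share a segment of length more than $\ell(g)+\ell(\theta^{-1}g)$. So these elements commute, and $Y=Y_0$.

For (b), Assertion~(a) gives a segment $\sigma\subseteq Y_0$ of length $(1+P)\ell(g)$ which separates $\pr(Y)$ from $\pr(Z)$. It lies in each of the four lines joining an endpoint of $Y$ to an endpoint of $Z$. By Claim~1, some interior point $y$ of an edge of $\theta^{-1}Y_0$ lies in each of the four lines joining an endpoint of $Y_0$ to an endpoint of $\theta^{-1}Z$. Thus $y$ separates $Y_0$ from $\theta^{-1}Z$. The line $\theta^{-1}Z$ therefore has the same projection to $Y_0$ as $y$. So $\pr(\theta^{-1}Z)\subseteq\pr(\theta^{-1}Y_0)$, and we conclude by~(a).

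For (c), the same argument gives a segment of the axis of $\theta g$, of length at least $\ell(\theta g)$, which lies in each of the four lines joining an endpoint of $Y$ to an endpoint of $Z$. The intersection of these four lines is a compact set $I$ which does not depend on $\theta$. We have $(\theta g)I\cap I\neq\varnothing$, which leaves finitely many possibilities for $\theta g$. This proves Claim~2.

\medskip
Fix a Cayley graph of $E$ for a finite generating set. To the line $Y=\theta Y_0$, associate the copy $\mathcal{C}(Y)$ of this graph with vertex set $\theta E$. Fix a fundamental domain $I_0\subseteq Y_0$ for $\langle g\rangle$. For $Z\neq Y$, put
\[
\pi_Y(Z)=\{\theta'\in\theta E\mid\pr(\theta'^{-1}Z)\cap I_0\neq\varnothing\}.
\]
These sets are nonempty and depend equivariantly on $(Y,Z)$. The group $E$ is a finite union of cosets of $\langle\ad_g\rangle$, and each coset representative coarsely commutes with $\pr$. Hence the diameter of $\pi_Y(Z)\cup\pi_Y(Z')$ is bounded above and below by fixed increasing affine functions of $d_0(\theta^{-1}Z,\theta^{-1}Z')$.

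By Claim~2, the projection axioms of Bestvina, Bromberg and Fujiwara therefore hold for some constant $\vartheta'$. That is:
\begin{itemize}
\item each $\pi_Y(Z)$ has diameter at most $\vartheta'$;
\item among three distinct lines, at most one sees the projections of the other two at distance more than $\vartheta'$;
\item two given lines have projections at distance more than $\vartheta'$ on only finitely many others.
\end{itemize}
By \cite[Theorems~A and~B]{BBF}, the group $\Aut(L)$ acts on a hyperbolic space containing the graphs $\mathcal{C}(Y)$, equivariantly, as isometrically embedded convex subsets. The nearest point projection of any one of them to any other has uniformly bounded diameter.

The element $\ad_g$ is loxodromic on $\mathcal{C}(Y_0)$. Suppose that $\theta$ moves by at most $D$ two points of $\mathcal{C}(Y_0)$ which are far enough apart in terms of $D$. Then $\mathcal{C}(\theta Y_0)$ has a large projection to $\mathcal{C}(Y_0)$, so $\theta\in E$. Since $E$ acts properly on $\mathcal{C}(Y_0)$, there are only finitely many such $\theta$.
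\end{proof}

\begin{prop}\label{inner}
Let $F$ be a free group of finite rank. Every subgroup $H$ of $\Aut(F)$ which contains two noncommuting inner automorphisms maps onto an acylindrically hyperbolic group.
\end{prop}

\begin{proof}
The subgroup $N=\{g\in F\mid\ad_g\in H\}$ is nonabelian and $H$-invariant. Let $L$ and $g\in N$ be given by Lemma~\ref{filling}. The image of $H$ in $\Aut(L)$ contains a copy of $N$, so it is not virtually cyclic. It contains $\ad_g$, which is WPD by Lemma~\ref{wpd}.
\end{proof}

\section{Proof of the main result and applications}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on $n$. Let $H$ be a nonabelian subgroup of $\IA$. If $n=2$, then $H$ is a torsion-free subgroup of the virtually free group $\mathrm{GL}_2(\ZZ)$. So it is a nonabelian free group, and is itself acylindrically hyperbolic.

Let $n\geq3$. By Theorem~\ref{IA}(2), the group $H$ contains a nonabelian free group. Let $\F$ be maximal among proper $H$-invariant free factor systems. If the image of $H$ in $\Out(A)$ is nonabelian for some $[A]\in\F$, we apply the induction hypothesis to this image. So we may assume that all these images are abelian.

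\step{Case 1.} Suppose that $\F$ is nonsporadic.

\medskip
By Theorem~\ref{IA}(3), the group $H$ contains an element $\phi$ which is fully irreducible relative to $\F$. If $\F=\varnothing$, then $\phi$ is a loxodromic WPD element for the action on the free factor graph \cite{BF}. So $H$ is acylindrically hyperbolic. If $\F\neq\varnothing$, Proposition~\ref{elementary} shows that $H$ has no finite orbit in the boundary of the relative free factor graph. Proposition~\ref{general} then gives the required quotient.

\step{Case 2.} Suppose that $\F$ is sporadic.

\medskip
If $\F=\{[A],[B]\}$ with $F_n=A\ast B$, every element of $H$ has a unique representative preserving both $A$ and $B$. Restriction embeds $H$ in $\Aut(A)\times\Aut(B)$.

If $\F=\{[A]\}$ with $F_n=A\ast\langle t\rangle$, put $B=tAt^{-1}$. Since $H\subseteq\IA$, every element of $H$ has a unique representative which preserves $A$ and sends $t$ to $ta$ for some $a\in A$. This representative also preserves $B$. As $A$ has rank $n-1\geq2$, its center is trivial, so restriction again embeds $H$ in $\Aut(A)\times\Aut(B)$.

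In both situations, the images of $H$ in $\Out(A)$ and $\Out(B)$ are abelian. So $[H,H]$ maps to a group of inner automorphisms in each factor. The group $[H,H]$ is nonabelian, hence so is one of its two projections. Proposition~\ref{inner} applies to the corresponding projection of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sq}]
The group $\Aut(F_n)$ embeds in $\Out(F_{n+1})$, so it is enough to consider a subgroup $H$ of $\Out(F_n)$. If $H$ is not virtually abelian, then $H\cap\IA$ maps onto an acylindrically hyperbolic group. Such groups are SQ-universal \cite{DGO,Osi}. Hence $H\cap\IA$ is SQ-universal, and so is its finite extension $H$ \cite{Neu}. The second assertion follows because a group with an SQ-universal quotient is SQ-universal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hb}]
An acylindrically hyperbolic group has an infinite dimensional space of homogeneous quasimorphisms modulo homomorphisms \cite{BFu,Osi}. Pulling back along the surjection of Theorem~\ref{main} embeds this space in the corresponding space for $H$. The latter embeds in $H^2_b(H,\mathbb{R})$.
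\end{proof}

\end{document}
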